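\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[linktocpage=true]{hyperref}

\title[Pencils of plane cubics]{Rank Jumps and the Hilbert Property for Pencils of Plane Cubics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{question}[definition]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Jac}{Jac}
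\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{abstract}
We prove that, in every generically smooth pencil of plane cubics over a number field, the members whose Mordell--Weil rank exceeds the generic rank by at least two form a set which is not thin. When the associated genus one fibration has integral fibres, we show that its fibre square has the Hilbert property over any Hilbertian field of characteristic zero. As an application, we establish the Hilbert property for the del Pezzo surfaces of degree one which arise as Jacobians of such pencils, including those of Picard rank one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A pencil of plane cubics has a member through each point of the plane, so it is easy to find members with one rational point. Two independent rational points on a single member are harder to find. If the pencil is spanned by the forms $F$ and $G$, such a pair is a rational point of the threefold
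\[
F(p)G(q)=F(q)G(p)
\]
in $\PP^2\times\PP^2$. This threefold has trivial canonical class, and for a general pencil it admits no rational parametrisation.

Its arithmetic bears on two problems. The first concerns \emph{rank jumps}. Let $r$ be the rank of the generic fibre of a non-constant elliptic surface over a number field. By Silverman's theorem \cite{Sil}, all but finitely many fibres over rational points have rank at least $r$, and one asks how often the rank is larger. For geometrically rational surfaces, Billard \cite{Bil} and Salgado \cite{Sal} gave conditions under which infinitely many fibres have rank at least $r+1$ or $r+2$. Loughran and Salgado \cite{LS} and Dias Costa and Salgado \cite{DCS} went on to obtain jumps on sets which are not thin (see Section \ref{sec:background} for this notion). In these works, jumps by two or more come from conic fibrations. The Jacobian of a pencil of cubics with nine conjugate base points has no conic fibration over the ground field.

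The second problem is the conjecture, going back to Colliot-Th\'el\`ene and Sansuc \cite{CTS}, that unirational varieties over number fields have the \emph{Hilbert property}, meaning that their rational points are not thin. For del Pezzo surfaces of degree at least two, this follows from the work of Demeio, Streeter and Winter \cite{DSW1}. In degree one, Streeter \cite{Str} proved it for surfaces with a conic fibration, and further surfaces are treated in \cite{DSW2} by means of additional families of curves of low genus. No del Pezzo surface of degree one and Picard rank one was known to be unirational until Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP} obtained examples from Jacobians of pencils of cubics. Their parametrisation has degree nine, so the rational points which it produces form a thin set. The two problems thus lead to the following question.

\begin{question}\label{question}
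Consider a pencil of plane cubics over a number field. Does the rank jump by two on a set of members which is not thin? If the Jacobian of the pencil is the blow-up of a del Pezzo surface of degree one, does this surface have the Hilbert property?
\end{question}

We answer both parts affirmatively. The method of propagating points along several genus one fibrations is due to Corvaja and Zannier \cite{CZ} and Demeio \cite{Dem1,Dem2}. We apply it to the threefold above, since the Jacobian comes with only one fibration. The point is that, besides its two projections, the threefold has a third genus one fibration, which sends $(p,q)$ to the line through $p$ and $q$. This fibration is defined over the ground field whatever the Galois action on the base points.

\subsection{Results}
Our main theorem concerns fibre squares. The terminology is fixed in Section \ref{sec:conventions}.

\begin{theorem}\label{thm:square}
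Let $\pi:Z\to\PP^1$ be an anticanonical fibration over a Hilbertian field $k$. Assume that either
\begin{enumerate}[label=(\alph*)]
\item $\pi$ is the fibration of a pencil of plane cubics, or
\item $Z$ is unirational and has a conic fibration.
\end{enumerate}
Then the threefold $Z\times_{\PP^1}Z$ has the Hilbert property.
\end{theorem}

\begin{remark}
When the singular fibres of $\pi$ are nodal, $Z\times_{\PP^1}Z$ is birational to one of the Calabi--Yau threefolds studied by Schoen \cite{Sch}.
\end{remark}

Taking the difference of the two points gives the next result.

\begin{theorem}\label{thm:dp}
Let $Y$ be a del Pezzo surface over a Hilbertian field $k$, and let $S$ be the del Pezzo surface of degree one associated to an admissible pencil on $Y$. Then $S$ has the Hilbert property in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $Y=\PP^2$;
\item $Y$ is unirational and has a conic fibration;
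\item $Y$ has degree $4$ and $Y(k)\neq\emptyset$.
\end{enumerate}
\end{theorem}

In case (a), the surface $S$ has Picard rank one whenever the nine base points are conjugate, and the surfaces of this kind over $\QQ$ are Zariski dense in the moduli space \cite[\S\S3--4]{CLOP}. One of them is
\[
y^2=x^3+uv^2(3u-v)x+\tfrac14uv\,(4v^4-23uv^3-18u^2v^2+u^3v-4u^4).
\]

\begin{remark}
We do not prove the Hilbert property for all unirational del Pezzo surfaces of degree one. For instance, our method does not cover a general pencil on a del Pezzo surface $Y$ of Picard rank one and degree $2$, $3$ or $5$.
\end{remark}

For rank jumps we need no hypothesis on the base points or on the singular members, and we obtain weak approximation.

\begin{theorem}\label{thm:rank}
Let $(C_t)_{t\in\PP^1}$ be a generically smooth pencil of plane cubics over a number field $k$, and let $r$ be the rank over $k(t)$ of the Jacobian of its generic member. Let $R$ be the set of $t\in\PP^1(k)$ such that $C_t$ is smooth, has a rational point, and has Jacobian of rank at least $r+2$. Then $\bigcup_{t\in R}C_t(k)$ is dense in $\prod_{v\in\Sigma}\PP^2(k_v)$ for every finite set of places $\Sigma$. In particular, $R$ is not thin.
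\end{theorem}

Every smooth real cubic has infinitely many real points, so for $k=\QQ$ the set $R$ is also dense in $\PP^1(\mathbb{R})$.

\subsection{Conventions}\label{sec:conventions}
All fields have characteristic zero, and varieties are geometrically integral and quasi-projective. Morphisms and unirationality are understood over the ground field $k$ unless we say otherwise. By a \emph{conic fibration} of a smooth projective surface we mean a morphism to $\PP^1$ whose general geometric fibre is isomorphic to $\PP^1$.

The \emph{fibration of} a generically smooth pencil of plane cubics $(C_t)$ is the map $Z\to\PP^1$, where $Z$ is the minimal desingularisation of $\{(p,t):p\in C_t\}$.

\begin{definition}
An \emph{anticanonical fibration} is a morphism $\pi:Z\to\PP^1$, with $Z$ a smooth projective geometrically rational surface, all of whose geometric fibres are integral members of $|-K_Z|$.
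\end{definition}

Following \cite{CLOP}, we call a pencil of anticanonical curves on a del Pezzo surface \emph{admissible} if its base scheme is reduced, its generic member is smooth and all its geometric members are irreducible. Blowing up the base scheme gives an anticanonical fibration.

\begin{remark}
Over $\kbar$, an anticanonical fibration has sections, namely the $(-1)$-curves of $Z$. Its relatively minimal Jacobian is therefore geometrically isomorphic to $Z$. Contracting the zero section of the Jacobian gives a del Pezzo surface of degree one (see \cite[\S\S2--3]{CLOP}), which we call the surface \emph{associated} to the fibration or to the pencil.
\end{remark}

\section{Background}\label{sec:background}

We first recall thin sets, for which our reference is \cite[Ch.~3]{Ser}.

\begin{definition}
A \emph{cover} of a variety $X$ is a finite surjective morphism $V\to X$ of degree at least $2$ from a normal variety $V$. A subset of $X(k)$ is \emph{thin} if, outside some proper closed subset of $X$, each of its points lifts to a $k$-point on one of finitely many fixed covers. The variety $X$ has the \emph{Hilbert property} when $X(k)$ is not thin.
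\end{definition}

The Hilbert property depends only on the function field of $X$. The field $k$ is \emph{Hilbertian} when $\mathbb{A}^1$ has this property, in which case so does every $\mathbb{A}^n$.

\begin{remark}\label{rem:thin}
Let $f:X'\to X$ be a dominant morphism of varieties with geometrically integral generic fibre. For any cover $V\to X$, the algebra $k(V)\otimes_{k(X)}k(X')$ is a field. It follows that preimages of thin sets under $f$ are thin. In particular, if $X'$ has the Hilbert property, then so does $X$.
\end{remark}

Faltings' theorem is not available over an arbitrary Hilbertian field, so we shall propagate points over a function field and specialise at the end. For the rest of this section, $K$ is a finitely generated extension of $\kbar$.

\begin{definition}
Let $E$ be an elliptic curve over $K$. A point $a\in E(K)$ is \emph{constant} if there are an elliptic curve $E_0$ over $\kbar$ and an isomorphism of elliptic curves $E_{\Kbar}\cong(E_0)_{\Kbar}$ taking $a$ into $E_0(\kbar)$. It is \emph{moving} if it is neither torsion nor constant.
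\end{definition}

Being moving is unaffected by finite extensions of $K$, and for $n\neq0$ the point $na$ is moving if and only if $a$ is. The following criterion is a variant of the argument used by Bogomolov and Tschinkel \cite{BT} for saliently ramified multisections.

\begin{lemma}\label{lem:moving}
Let $U$ be a normal variety over $\kbar$, let $\cE\to U$ be an elliptic scheme, and let $a$ be a non-zero section which vanishes at some point of $U$. Then $a$ is moving as a point over $\kbar(U)$.
\end{lemma}

\begin{proof}
Each $\cE[n]$ is finite \'etale over $U$, so a torsion section which vanishes at one point is zero. Hence $a$ is not torsion.

Suppose that $a$ is constant. The isomorphism in the definition exists over a finite extension of $\kbar(U)$; let $U'$ be the normalisation of $U$ in this extension. Homomorphisms between abelian schemes over a normal base extend from the generic point \cite[Prop.~I.2.7]{FC}. Thus $\cE_{U'}\cong E_0\times U'$, and $a$ corresponds to a constant section. It vanishes at a point of $U'$, so it is zero, a contradiction.
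\end{proof}

We use the Mordell conjecture over function fields in the following form.

\begin{theorem}[Manin, Grauert; see {\cite{Gra,Man63}}]\label{thm:MG}
Let $D$ be a smooth projective geometrically connected curve of genus at least $2$ over $K$. If $D(K)$ is infinite, then there are a curve $D_0$ over $\kbar$ and an isomorphism $D_{\Kbar}\cong(D_0)_{\Kbar}$ taking all but finitely many points of $D(K)$ into $D_0(\kbar)$.
\end{theorem}

\begin{lemma}\label{lem:lift}
Let $C$ be a smooth projective curve of genus one over $K$ with Jacobian $E$, and let $x\in C(K)$ and $a\in E(K)$. Let $f:D\to C$ be a finite morphism of degree at most $e$, where $D$ is a smooth projective curve, not necessarily connected.
\begin{enumerate}[label=(\roman*)]
\item If $a$ is moving and all geometric components of $D$ have genus at least $2$, then $x+na\in f(D(K))$ for only finitely many integers $n$.
\item If all geometric components of $D$ have genus one and $e!$ divides $n$, then $x+na\in f(D(K))$ if and only if $x\in f(D(K))$.
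\end{enumerate}
\end{lemma}

\begin{proof}
A component of $D$ with a $K$-point is geometrically connected, so we may assume that $D$ is geometrically connected.

(i) The points $x+na$ are distinct. If infinitely many of them lift, then Theorem \ref{thm:MG} gives a curve $D_0$ and points $y,y'\in D_0(\kbar)$ lying over $x+na$ and $x+n'a$ for some $n\neq n'$. The map $f_*:\Jac(D_0)_{\Kbar}\to E_{\Kbar}$ is surjective, and its kernel is defined over $\kbar$ by Chow's rigidity theorem \cite[\S3]{Con}. Hence $E_{\Kbar}$ and $f_*$ descend to $\kbar$. Then $(n-n')a=f_*[y-y']$ is constant, a contradiction.

(ii) Here $f_*:\Jac(D)\to E$ is an isogeny whose degree divides $n$. Using the dual isogeny, we find $z\in\Jac(D)(K)$ with $f_*z=na$. Then $f(y\pm z)=f(y)\pm na$ for all $y\in D(K)$.
\end{proof}

\section{Fibre squares and del Pezzo surfaces}

In this section we construct the third fibration and prove Theorems \ref{thm:square} and \ref{thm:dp}. With Theorem \ref{thm:rank} in mind, we carry out the construction in each of the following situations.
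\begin{enumerate}[label=(\Alph*)]
\item $\pi:Z\to\PP^1$ is the fibration of a generically smooth pencil of plane cubics in which no geometric member is a triple line. We let $H$ be the pull-back of the class of a line and put $d=3$.
\item $\pi:Z\to\PP^1$ is an anticanonical fibration and $\rho:Z\to\PP^1$ is a conic fibration. We let $H$ be the class of a fibre of $\rho$ and put $d=2$.
\end{enumerate}
These include cases (a) and (b) of Theorem \ref{thm:square} respectively. In both, $H$ has degree $d$ on the fibres of $\pi$.

Let $O\subset\PP^1$ be the open set over which $\pi$ is smooth, put $Z_O=\pi^{-1}(O)$, and let $\cJ\to O$ be the Jacobian of $Z_O\to O$. For a point $p$ on a smooth fibre $C$, define
\[
h(p)=[\,dp-H|_C\,]\in\Jac(C).
\]
The morphism $h:Z_O\to\cJ$ is finite \'etale. Hence, for each $n\geq1$, the curve
\[
Z[n]=\{p\in Z_O:nh(p)=0\}
\]
is finite \'etale over $O$. Finally, put $W=Z_O\times_OZ_O$. The two projections $\pr_1,\pr_2:W\to Z_O$ are smooth projective families of curves of genus one.

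We now define a surface $T$, a rational map $\lambda:W\dashrightarrow T$, and two smooth curves $Q_1,Q_2\subset Z$ of genus zero for each point of $T$.

In situation (A), let $T$ be the open set of lines $\ell\subset\PP^2$ which miss the base points and for which the degree three map $\pi|_\ell$ has four distinct branch points, at least one of them in $O$. Put $Q_1=Q_2=\ell$, and let $\lambda(p,q)$ be the line through $p$ and $q$.

In situation (B), let $T\subset\PP^1\times\PP^1$ be the open set of pairs $(s_1,s_2)$ for which the curves $Q_i=\rho^{-1}(s_i)$ are smooth and the branch loci of the double covers $\pi|_{Q_i}$ are disjoint and contained in $O$. Put $\lambda(p,q)=(\rho(p),\rho(q))$.

In both situations, let $W'\subset W$ be the open set of pairs $(p,q)$ with $p\neq q$ and $\lambda(p,q)\in T$.

\begin{lemma}\label{lem:third}
The set $T$ is non-empty, and $W'$ is a dense open subset of a smooth projective family $\lambda:\cB\to T$ of geometrically connected curves of genus one. Each geometric fibre is a curve of bidegree $(2,2)$ in $Q_1\times Q_2$.
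\end{lemma}

\begin{proof}
Consider (A). The flex tangents of the smooth members form a family of dimension at most one, and a general line meets each of the finitely many singular members in at least two distinct points. So, for general $\ell$, the map $\pi|_\ell$ is nowhere totally ramified, and it has four distinct branch points by the Riemann--Hurwitz formula. Distinct smooth cubics have distinct dual curves, so the tangent lines of the smooth members are dense in the dual plane. Thus $T\neq\emptyset$.

For $\ell\in T$, the curve $\pi(p)=\pi(q)$ in $\ell\times\ell$ has bidegree $(3,3)$. We take as fibre of $\cB$ the curve residual to the diagonal. It is smooth off the diagonal, because no fibre of $\pi|_\ell$ contains two ramification points. It meets the diagonal only at ramification points, where its equation in suitable formal coordinates is $(x^2-y^2)/(x-y)=0$. Hence it is smooth everywhere.

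For (B), we move the branch points as in \cite[\S3]{Str}. Each geometric fibre of $\pi$ is integral and has degree two under $\rho$, so it meets all but finitely many fibres of $\rho$ in two distinct points. Thus the branch locus of $\pi|_{\rho^{-1}(s)}$ avoids any given finite set for general $s$. Choosing first $s_1$ and then $s_2$ shows that $T\neq\emptyset$. We take as fibre of $\cB$ the curve $Q_1\times_{\PP^1}Q_2$, which is smooth because the branch loci are disjoint.

In both cases we obtain a smooth curve of bidegree $(2,2)$, which is connected and has genus one. By construction, $W'$ is the open subset of $\cB$ where $p\neq q$ and $\pi(p)\in O$.
\end{proof}

Let $\iota$ be the involution of $\cB$ which, on each fibre, exchanges the two sheets of the projection to $Q_1$. A point $(p,q)\in W'$ is fixed by $\iota$ exactly when $\pi|_{Q_2}$ is ramified at $q$. Our initial supply of points comes from the morphisms
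\[
\sigma_j:Z_O\to W,\qquad \sigma_j(p)=(p,\,p+jh(p))\qquad(j\in\mathbb{Z}).
\]

\begin{proposition}\label{prop:start}
There are integers $j\neq0$ and $N\geq1$ and a point $p_0\in Z[N](\kbar)$ such that
\begin{enumerate}[label=(\roman*)]
\item $\sigma_j(p_0)$ lies in $W'$ and is fixed by $\iota$;
\item the image under $\sigma_j$ of the generic point of $Z_O$ is not fixed by $\iota$;
\item the rational map $\lambda\circ\sigma_j$ is dominant.
\end{enumerate}
\end{proposition}

\begin{proof}
We work over $\kbar$. We first find a fixed point $(p_0,q_0)\in W'$ of $\iota$ such that $[p_0-q_0]$ has odd order.

In situation (A), the points $q\in Z_O$ at which the tangent line to the cubic belongs to $T$ form a non-empty open set. This set contains all but finitely many points of some smooth fibre $C$. As $h:C\to\Jac(C)$ is surjective, it contains a point $q_0\in C$ with $h(q_0)$ of odd order. Let $p_0$ be the residual intersection point of the tangent line at $q_0$. Then $p_0\neq q_0$, since $T$ contains no flex tangent, and $[p_0-q_0]=-h(q_0)$.

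In situation (B), choose $(s_1,s_2)\in T$ and a ramification point $q_0$ of $\pi|_{Q_2}$. It lies on a smooth fibre $C$. All but finitely many $p\in C$ satisfy $(\rho(p),s_2)\in T$, and among them we choose $p_0\neq q_0$ with $[p_0-q_0]$ of odd order.

Let $N$ be the order of $[p_0-q_0]$. In both situations $H|_C\sim2q_0+(d-2)p_0$, so
\[
h(p_0)=2[p_0-q_0].
\]
Hence $p_0\in Z[N]$, and $\sigma_j(p_0)=(p_0,q_0)$ whenever $2j\equiv-1\pmod N$. Since $N$ is odd, (i) holds for infinitely many $j$, and from now on we consider only these.

The images $\Delta_j=\sigma_j(Z_O)$ are pairwise distinct prime divisors of $W$. The fixed locus of $\iota$ is a proper closed subset, so (ii) fails for only finitely many $j$.

Suppose that (iii) fails for $j$. Then $\Delta_j\cap W'$ dominates an irreducible curve $\Gamma\subset T$. The preimage of $\Gamma$ in $\cB$ is an irreducible surface, so $\Delta_j\cap W'=\lambda^{-1}(\Gamma)\cap W'$. In particular, $\Delta_j$ contains $B_0\cap W'$, where $B_0\subset Q_1\times Q_2$ is the fibre of $\lambda$ through $(p_0,q_0)$. If this happened for two values $j>j'$, then $(j-j')h(p)=0$ for all $(p,q)\in B_0\cap W'$. The curve $Q_1\cap Z_O$ would then be a component of $Z[j-j']$, and so \'etale over $O$. But $\pi|_{Q_1}$ has a branch point in $O$ by the definition of $T$. Thus (iii) fails for at most one $j$.
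\end{proof}

Fix $j$, $N$ and $p_0$ as in the proposition. Let $w\in W'(k(Z))$ be the point defined by $\sigma_j$, and let $B$ be the fibre of $\cB\to T$ through $w$, a curve over $k(Z)$. Put
\[
b=[w-\iota(w)]\in\Jac(B)(k(Z)),\qquad w_n=w+nb\in B(k(Z)).
\]

\begin{corollary}\label{cor:moving}
The point $b$ is moving over $\kbar(Z)$. Moreover, if $w_n$ lies in $W'$ and $\pr_1(w_n)\notin Z[N]$, then $h(\pr_1(w_n))$ is moving over $\kbar(Z)$.
\end{corollary}

\begin{proof}
Let $U=\sigma_j^{-1}(W')_{\kbar}$. The point $b$ extends to a section of the Jacobian of $\cB\times_TU$, which vanishes at $p$ exactly when $\iota$ fixes $\sigma_j(p)$. By Proposition \ref{prop:start} and Lemma \ref{lem:moving}, it is moving.

Likewise, $w_n$ extends to a morphism $U\to\cB_{\kbar}$, and $w_n(p_0)=\sigma_j(p_0)$ because $b(p_0)=0$. After shrinking $U$ around $p_0$, this morphism takes values in $W'$. Then $Nh(\pr_1(w_n))$ is a section of the pull-back of $\cJ$ along $\pi\circ\pr_1\circ w_n$. It vanishes at $p_0$ and is non-zero by assumption, so Lemma \ref{lem:moving} applies again.
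\end{proof}

Let $V\to W$ be a cover and let $\varphi\in\{\lambda,\pr_1,\pr_2\}$. Normalising the smooth projective generic fibre of $\varphi$ in $k(V)$ gives a curve whose geometric components are conjugate, and so have a common genus $g\geq1$. We say that $V$ is \emph{ramified along $\varphi$} if $g\geq2$. By the Riemann--Hurwitz formula, this holds as soon as $V\to W$ is branched over a prime divisor which dominates the base of $\varphi$.

\begin{lemma}\label{lem:ramified}
If $\pi$ is an anticanonical fibration, then every cover of $W$ is ramified along at least one of $\lambda$, $\pr_1$ and $\pr_2$.
\end{lemma}

\begin{proof}
We may assume that $k=\kbar$. Let $Z^\circ\subset Z$ be the complement of the finitely many singular points of fibres of $\pi$. Since $Z$ is rational, $Z^\circ$ is simply connected. The threefold $W^\circ=Z^\circ\times_{\PP^1}Z^\circ$ is smooth and contains $W$ as a dense open subset.

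Every prime divisor $\Delta$ of $W^\circ$ dominates the base of one of the three fibrations. Indeed, the fibres of $\pr_1:W^\circ\to Z^\circ$ are irreducible curves. So, if $\pr_1|_\Delta$ is not dominant, then $\Delta=\pr_1^{-1}(\Gamma)$ for a curve $\Gamma\subset Z^\circ$. If $\Gamma$ dominates $\PP^1$, then $\pr_2|_\Delta$ is dominant. Otherwise $\Gamma$ is the smooth locus of a fibre of $\pi$, and $\Delta=\Gamma\times\Gamma$. In that case $\lambda|_\Delta$ is dominant: in (A) a general line meets $\Gamma$ in three distinct points, and in (B) the map $\rho|_\Gamma$ is non-constant.

Suppose that a cover $V$ is ramified along none of the three fibrations, and let $V^\circ$ be the normalisation of $W^\circ$ in $k(V)$. By the previous paragraph and purity of the branch locus, $V^\circ\to W^\circ$ is \'etale.

Choose a section $\epsilon$ of $\pi$; it lies in $Z^\circ$. The surfaces $Z^\circ\times_{\PP^1}\epsilon$ and $\epsilon\times_{\PP^1}Z^\circ$ are simply connected, so $V^\circ$ is trivial over both. Let $C$ be the geometric generic fibre of $\pi$. The fundamental group of $C\times C$ is generated by those of $C\times\{\epsilon\}$ and $\{\epsilon\}\times C$, so $V^\circ$ is trivial over $C\times C$. On the other hand, the generic fibre of $V^\circ\to\PP^1$ is connected and has a rational point above $(\epsilon,\epsilon)$, so it is geometrically connected. Hence $V\to W$ has degree one, a contradiction.
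\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
Let $V_1,\dots,V_m$ be covers of $W$, all of degree at most $e$, and let $W_0\subset W$ be a dense open subset. We must find a point of $W_0(k)$ which lifts to no $V_i(k)$.

We may shrink $W_0$ so that it lies in $W'$, is disjoint from $\pr_1^{-1}(Z[N])$, and each $V_i$ is \'etale over it. For each $i$ and each $\varphi\in\{\lambda,\pr_1,\pr_2\}$, normalise the total space of $\varphi$ in $k(V_i)$. Over a dense open subset of the base, the result is a smooth projective family of curves, and the genus of the geometric components of its fibres is constant. After shrinking $W_0$ again, we therefore have the following property.
\begin{itemize}
\item[$(*)$] Let $C$ be a fibre of $\varphi$, over any extension of $k$, which meets $W_0$. Then the restriction of $V_i$ to $C\cap W_0$ extends to a finite morphism $D\to C$ from a smooth projective curve. The geometric components of $D$ have genus at least $2$ if $V_i$ is ramified along $\varphi$, and genus one otherwise.
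\end{itemize}

Since $Z$ is unirational, $k(Z)$ has a finite extension $K_0=k(u,v)$ which is purely transcendental over $k$. Put $K=\kbar(u,v)$. We construct, in three steps, a point of $W_0(K_0)$ which lifts to no $V_i(K)$.

First we move along $\lambda$. By Proposition \ref{prop:start}(iii), the curve $B$ meets $W_0$. The points $w_n$ are distinct, so all but finitely many lie in $W_0$. By Corollary \ref{cor:moving}, property $(*)$ and Lemma \ref{lem:lift}(i), we can choose one of them, say
\[
x_1=(p,q)\in W_0(K_0),
\]
which lifts to no $V_i(K)$ with $V_i$ ramified along $\lambda$. Let $C$ be the fibre of $\pi$ containing $p$ and $q$. The point $a=h(p)\in\Jac(C)(K_0)$ is moving, again by Corollary \ref{cor:moving}.

Next we move along the fibre $C\times\{q\}$ of $\pr_2$. For all but finitely many multiples $n$ of $e!$, the point
\[
x_2=(p+na,\,q)
\]
lies in $W_0(K_0)$ and, by Lemma \ref{lem:lift}(i), lifts to no $V_i(K)$ with $V_i$ ramified along $\pr_2$. Fix such an $n$. If $V_i$ is not ramified along $\pr_2$, then Lemma \ref{lem:lift}(ii) shows that $x_2$ lifts to $V_i(K)$ only if $x_1$ does. Thus $x_2$ lifts to no $V_i(K)$ with $V_i$ ramified along $\lambda$ or $\pr_2$.

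Finally, the same argument on the fibre $\{p+na\}\times C$ of $\pr_1$ gives a multiple $n'$ of $e!$ such that
\[
x_3=(p+na,\,q+n'a)
\]
lies in $W_0(K_0)$ and lifts to no $V_i(K)$ with $V_i$ ramified along $\lambda$, $\pr_2$ or $\pr_1$. By Lemma \ref{lem:ramified}, this accounts for every $V_i$.

The point $x_3$ defines a $k$-morphism $g:U\to W_0$ on a dense open subset $U\subset\mathbb{A}^2$. Each $U\times_WV_i\to U$ is finite \'etale and has no section, so all its components have degree at least two. The points of $U(k)$ which lift to one of these components form a thin set. As $k$ is Hilbertian, some $y\in U(k)$ lies outside this set, and $g(y)$ is the required point.
\end{proof}

To treat quartic del Pezzo surfaces, we replace the fibration by another one with the same Jacobian.

\begin{lemma}\label{lem:quartic}
Let $Z\to\PP^1$ be obtained from an admissible pencil on a del Pezzo surface $Y$ of degree $4$. Then there is an anticanonical fibration $Z'\to\PP^1$ with the same Jacobian such that $Z'$ has a conic fibration and is rationally dominated by $Z$.
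\end{lemma}

\begin{proof}
Let $C$ be the generic fibre of $Z\to\PP^1$, and let $Z'$ be the relatively minimal model of $\Pic^2_C$. Since $C$ has a point over $\kbar(t)$, the fibrations $Z$ and $Z'$ are geometrically isomorphic, so $Z'\to\PP^1$ is anticanonical. The map $p\mapsto[2p]$ is a dominant rational map $Z\dashrightarrow Z'$.

Write $Y\subset\PP^4$ as the base locus of a pencil of quadrics with symmetric matrices $M_s$. Let $\xi_t$ be the coefficient vector of the hyperplane containing $C$; its entries are linear in $t$. For a divisor class of degree two on $C$, the lines spanned by its effective divisors form a ruling of a quadric surface containing $C$. This identifies $\Pic^2_C$ with the double cover of the $s$-line which parametrises such quadrics together with a ruling. Up to squares, the discriminant of the restriction of $M_s$ to the hyperplane is $\xi_t^{\mathsf T}\operatorname{adj}(M_s)\xi_t$. Hence $Z'$ is birational to the surface
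\[
y^2=\xi_t^{\mathsf T}\operatorname{adj}(M_s)\,\xi_t .
\]

The right-hand side has degree at most two in $t$. So a general geometric fibre of $s:Z'\dashrightarrow\PP^1$ is either a rational bisection or a union of two sections. The second case cannot occur, since sections are $(-1)$-curves and do not move.

Resolve the map $s$ by a sequence of blow-ups $\beta:Z''\to Z'$, and let $Q\subset Z''$ be a general fibre. Then $-K_{Z''}\cdot Q=2$ by adjunction, and $-\beta^*K_{Z'}\cdot Q=2$ because $Q$ is a bisection. Every exceptional curve occurs in $K_{Z''}-\beta^*K_{Z'}$ with positive coefficient, so $Q$ meets none of them. Thus $s$ is a morphism on $Z'$, and it is a conic fibration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dp}]
Let $Z\to\PP^1$ be the anticanonical fibration obtained from the pencil. In cases (a) and (b), it satisfies the hypotheses of Theorem \ref{thm:square}. In case (c), the surface $Y$ is unirational by \cite[Thms.~29.4 and 30.1]{Man}. The fibration $Z'$ of Lemma \ref{lem:quartic} then satisfies those hypotheses, and we replace $Z$ by $Z'$ without changing $S$.

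In every case, $W$ has the Hilbert property. The morphism
\[
W\to\cJ,\qquad(p,q)\mapsto[p-q]
\]
is surjective, and its fibres are isomorphic to smooth fibres of $\pi$. By Remark \ref{rem:thin}, the surface $\cJ$ has the Hilbert property. Since $\cJ$ is birational to $S$, so does $S$.
\end{proof}

\section{Rank jumps}

We now prove Theorem \ref{thm:rank}. Let $k$ be a number field, and let $\pi:Z\to\PP^1$ be the fibration of a generically smooth pencil of plane cubics, which may contain a triple line. We keep the notation $O$, $\cJ$ and $h$, and write $J$ for the generic fibre of $\cJ$.

We use two standard results. By Merel's theorem \cite{Mer}, the orders of the $k$-rational torsion points of elliptic curves over $k$ are bounded. By Silverman's theorem \cite[Thm.~C]{Sil}, if $B$ is a curve over $k$ and $E$ is an elliptic curve over $k(B)$ which does not become constant over $\kbar(B)$, then the specialisation map on $E(k(B))$ is injective at all but finitely many points of $B(k)$.

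\begin{proposition}\label{prop:jump}
Let $\ell\subset\PP^2$ be a line over $k$ which misses the base points and is tangent to a smooth member at a point other than a flex. Let $B\to\PP^1$ be the Galois closure of $\pi|_\ell$, and let $p_1,p_2,p_3:B\to\ell$ be its three maps to $\ell$. Suppose that $[p_1(y)-p_2(y)]$ has infinite order for some $y\in B(k)$ lying over $O$. Then all but finitely many points of $B(k)$ map into $R$.
\end{proposition}

\begin{proof}
The geometric monodromy group of $\pi|_\ell$ is transitive and contains a transposition, so it is $\mathfrak S_3$. Hence $B$ is geometrically connected, and $k(B)/k(t)$ is Galois with group $\mathfrak S_3$.

In $J(k(B))\otimes\QQ$, the classes $[p_1-p_2]$ and $[p_2-p_3]$ span a quotient of the two-dimensional irreducible representation of $\mathfrak S_3$. Specialising at $y$ shows that this quotient is non-zero. It therefore has dimension two and meets the invariant subspace $J(k(t))\otimes\QQ$ trivially. Thus $J(k(B))$ has rank at least $r+2$.

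Suppose that $J$ becomes constant over $\kbar(B)$. Then the absolute Galois group of $\kbar(t)$ acts on the torsion of $J$ through $\mathfrak S_3$. This action is unramified over $O$, so it kills the transposition coming from the point of tangency, and is therefore trivial. By the criterion of N\'eron--Ogg--Shafarevich, $J$ has good reduction on all of $\PP^1_{\kbar}$, so it is constant over $\kbar(t)$. A base point of the pencil identifies $J$ with the generic member over $\kbar(t)$. Hence $Z_{\kbar}$ is birational to the product of an elliptic curve and $\PP^1$, which is absurd.

By Silverman's theorem, the rank is at least $r+2$ at all but finitely many $y'\in B(k)$. The corresponding cubic contains the rational point $p_1(y')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $\Omega$ be a non-empty open subset of $\prod_{v\in\Sigma}\PP^2(k_v)$. By weak approximation, $\PP^2(k)\cap\Omega$ is Zariski dense in $\PP^2$. It suffices to find $\ell$ and $y$ as in Proposition \ref{prop:jump} such that $p_1(y)\in\Omega$ and every neighbourhood of $y$ in $\prod_{v\in\Sigma}B(k_v)$ contains infinitely many points of $B(k)$. Indeed, some $y'\in B(k)$ close to $y$ then maps into $R$ and satisfies $p_1(y')\in\Omega$.

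Suppose first that no geometric member is a triple line, so that we are in situation (A). By Corollary \ref{cor:moving}, the section $b$ is not torsion, and neither is $h$. By Merel's theorem, the rational points at which $b$ or $h$ takes a torsion value lie in a proper closed subset. We can therefore choose $p\in\PP^2(k)\cap\Omega$, not a base point, such that $y=\sigma_j(p)$ is defined and lies in $W'$, and both $b(p)$ and $h(p)$ have infinite order.

Put $\ell=\lambda(y)$. This line belongs to $T$, and the fibre of $\cB$ over it is the Galois closure $B$ of $\pi|_\ell$, with projections $p_1$ and $p_2$. We have $p_1(y)=p$, and $[p_1(y)-p_2(y)]=-jh(p)$ has infinite order. The group $\prod_{v\in\Sigma}\Jac(B)(k_v)$ is compact, so every neighbourhood of its origin contains infinitely many multiples of $b(p)$. The points $y+nb(p)$ thus accumulate at $y$, as required.

Now suppose that some geometric member is a triple line. As in the proof of Lemma \ref{lem:third}, the tangent lines of the smooth members are dense in the dual plane. So we can choose $p\in\PP^2(k)\cap\Omega$ on a smooth member such that $h(p)$ has infinite order and the tangent line $\ell$ at $p$ misses the base points. Let $q$ be the residual intersection point of $\ell$ with this member. Then $[p-q]=h(p)$, and in particular $p$ is not a flex.

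The map $\pi|_\ell$ is simply ramified at $p$ and totally ramified at the triple line, so it has exactly one further branch point, which is simple. By the Riemann--Hurwitz formula, its Galois closure $B$ has genus zero. The three points of $B$ over $\pi(p)$ are distinguished by which of $p_1,p_2,p_3$ takes the value $q$, so they are rational. Hence $B\cong\PP^1$, and the point $y$ with $(p_1,p_2,p_3)(y)=(p,q,p)$ has the required properties.

This proves the density statement. If $R$ were thin, then $\bigcup_{t\in R}C_t(k)$ would be thin in $\PP^2$ by Remark \ref{rem:thin}. But a thin subset of $\PP^2(k)$ fails to be dense in $\prod_{v\in\Sigma}\PP^2(k_v)$ for some finite set $\Sigma$ \cite[Thm.~3.5.3]{Ser}. Hence $R$ is not thin.
\end{proof}

\end{document}
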